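\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\Ps}{\mathbb P}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\qed}{\hfill$\square$\bigbreak}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{fact}{Fact}[section]
\numberwithin{equation}{section}
\title{Fibrations of complex ball quotients and the independence of
theta constants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the quotient of the complex $n$-ball by a congruence lattice of the
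simplest type. We show that $X$ dominates no $k$-dimensional variety of general
type when $n$ is large compared with $k$. We also show that any $k\le n/2$
linearly independent theta constants on the ball are algebraically independent.
The bounds depend neither on the field nor on the level.
\end{abstract}

\section{Introduction}
Let $V$ be a Hermitian space over a CM field, of signature $(n,1)$ at one
infinite place and definite at the others. A congruence subgroup $\Gamma$ of
$SU(V)$ acts on the ball $\B^n$, and the quotient
$$X=\Gamma\backslash\B^n$$
is a quasi-projective variety. For some small $n$ it is birational to a
configuration space of points on $\Ps^1$ \cite{DM}. In the case of six points,
Matsumoto \cite{Mat} inverted the period map by fifteen theta constants on
$\B^3$, which satisfy
\begin{equation}\label{fermat}
\vartheta^3(12;34;56)-\vartheta^3(13;24;56)+\vartheta^3(14;23;56)=0.
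\end{equation}
Thus three theta constants map a ball quotient onto the Fermat cubic. This map
lifts the map which forgets two of the six points. For other weights, forgetful
maps give fibrations of ball quotients of dimension $2$ and $3$ over hyperbolic
curves, among them those of Livn\'e; see \cite{Der}. Two questions arise for a
general ball quotient. Which varieties of smaller dimension does it dominate, and
how few theta constants can satisfy an algebraic relation?

In this paper, we show that fibrations over small varieties of general type and
short theta relations both disappear in high dimension. More precisely, if $X$
dominates a smooth projective variety $Y$ of dimension $k$ with
$h^0(Y,mK_Y)\ge2$, then
\begin{equation}\label{main}
n\le 8mk(k+1).
\end{equation}
Hence for every $k$ there is an $n_0(k)$ such that no congruence quotient of
dimension $n>n_0(k)$ dominates a $k$-dimensional variety of general type
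(Theorem \ref{gentype}). The map is only assumed to be rational, and nothing is
assumed about the fundamental group of $Y$. The condition on the plurigenus is
needed, since in every dimension there are congruence quotients which map onto
elliptic curves.

We next show that, as soon as
$$2k\le n,$$
any $k$ linearly independent theta constants on $\B^n$ are algebraically
independent, whatever their characteristics are (Theorem \ref{indep}). In
particular, no relation in three theta constants like (\ref{fermat}) exists for
$n\ge6$. If $X$ is not compact, the same argument shows that any $k\le n/2$
linearly independent holomorphic $1$-forms have a non-zero wedge product. For
compact $X$ we obtain this for $n>8k(k-1)$.

Siu \cite{Siu} asked about surjective holomorphic maps between ball quotients of
different dimensions. It is shown in \cite{KM} that such a map between compact
quotients is never a submersion, but maps with singular fibres were not excluded.
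It is known from \cite{Clo} and \cite{Ven} that products of holomorphic forms
become non-zero after suitable Hecke translations of the factors. Our statement
on $1$-forms needs no translation. We do not treat non-congruence lattices or
lattices defined by division algebras.

The proof of (\ref{main}) combines a Bochner inequality for subbundles of the
cotangent bundle with the eigenvalue estimate of \cite{Her}, \cite{YY} and
\cite{BLY}. The idea of playing that estimate against the spectral gap of
congruence groups is taken from the gonality bound for modular curves
\cite{Abr}. The proof of the independence starts from the inner product formula
in the stable range \cite{Li}, which serves as a substitute for the Fourier
expansions of singular modular forms \cite{Fre}. We then isolate one non-zero
coefficient by maximizing a volume, using the shortest cycle argument familiar
from matroid intersection.

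\section{Congruence ball quotients}
Let $F$ be a totally real field of degree $d$ and $E$ a totally imaginary
quadratic extension of $F$. Let $V$ be a Hermitian space over $E$ as in the
introduction, with $n\ge2$. We put $G=SU(V)$ and $G_\infty=G(F\otimes\R)$. By a
congruence lattice we mean a lattice $\Gamma$ of $PU(n,1)$ containing the image
of a principal congruence subgroup of $G(F)$. The quotient $X$ is non-compact if
and only if $F=\Q$, and every non-uniform arithmetic lattice is commensurable
with such a $\Gamma$. It suffices to prove our results for a smaller congruence
lattice, so we assume that $\Gamma$ is neat. Let $\bar X$ be the smooth toroidal
compactification \cite{AMRT}, with $\bar X=X$ in the compact case.

We use the metric $g_{a\bar b}=-\partial_a\bar\partial_b\log(1-|z|^2)$, of
holomorphic sectional curvature $-4$, and write tensors in unitary frames. For a
$(1,0)$-form $\alpha$ we have
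\begin{equation}\label{curv}
[\nabla_c,\nabla_{\bar d}]\,\alpha_a=\delta_{cd}\alpha_a+\delta_{ad}\alpha_c.
\end{equation}
Put $\Box=\sum_a\nabla_a\nabla_{\bar a}$ on functions. The positive Laplacian is
$-4\Box$, and $|df|^2=4|\partial f|^2$ for real $f$. We denote by $\av(f)$ the
mean value of $f$ on $X$.

We need three standard properties of $X$.
\begin{itemize}
\item[(a)] Near a boundary divisor $q=0$, the norm of a holomorphic covariant
tensor on $\bar X$ is bounded by a power of $|\log|q||$. The function
$\log|\log|q||$ is integrable there.
\item[(b)] There are smooth functions $0\le\chi_j\le1$ of compact support, equal
to $1$ on any given compact set for large $j$, with $d\chi_j$ and $\Box\chi_j$
uniformly bounded. They are obtained from the Busemann functions of the cusps.
\item[(c)] If $X^\circ\subset X$ is Zariski open and dense, there are smooth
functions $0\le\chi'_j\le1$ of compact support in $X^\circ$, with $\chi'_j\to1$
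on $X^\circ$ and $\int|d\chi'_j|^2\to0$. This follows from (b), since a proper
analytic subset has capacity zero.
\end{itemize}

Let $\lambda_1(X)$ be the bottom of the spectrum of the Laplacian on functions of
mean zero. The following bound comes from \cite{BS} and \cite{GJ}; better ones
are in \cite{BC}.
\begin{fact}\label{gap}
We have $\lambda_1(X)\ge n-\frac14$.
\end{fact}
We recall the reason. A point $s(2n-s)$ of the spectrum, $0<s<n$, gives a
spherical function in the automorphic dual of $G$, of size $e^{-sr}$ at distance
$r$. Restrict it to $SU(V')$ for a plane $V'\subset V$ of signature $(1,1)$. By
\cite{BS}, the restriction is an integral of spherical functions in the
automorphic dual of $SU(V')$. The constant function has no mass, as the
restriction tends to $0$. The other ones are $O(e^{-r/2})$ uniformly, by the
bound $3/16$ of \cite{GJ} and the Jacquet--Langlands correspondence. Hence
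$s\ge1/2$.

\section{Subbundles of the cotangent bundle}
Let $\N$ be a holomorphic subbundle of $\Omega^1$ of rank $k$ over a dense
Zariski open set $X^\circ$, and let $\Pi$ be the orthogonal projection onto $\N$.
We denote by $\nabla'$ the $(1,0)$-part of $\nabla$. By (\ref{curv}), the mean
curvature of $\Omega^1$ is $n+1$. So the Gauss--Codazzi formula shows that the
mean curvature of $\det\N$ is
\begin{equation}\label{gauss}
k(n+1)-|\nabla'\Pi|^2 .
\end{equation}
The next proposition shows that, for $k$ small, the second term cancels almost
all of the first.

\begin{proposition}\label{bochner}
We have $\av(|\nabla'\Pi|^2)\ge k(n-k)$.
\end{proposition}
{\itshape Proof.} Let $B=(B_{a\bar b})$ be a smooth Hermitian tensor of compact
support. By (\ref{curv}) and its conjugate,
$$[\nabla_c,\nabla_{\bar d}]B_{a\bar b}
=\delta_{ad}B_{c\bar b}-\delta_{cb}B_{a\bar d},\qquad
\sum_a[\nabla_c,\nabla_{\bar a}]B_{a\bar b}=nB_{c\bar b}-\delta_{cb}\tr B.$$
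Integrating by parts twice, we get
$$\int\sum_{a,b,c}\nabla_cB_{a\bar b}\,\overline{\nabla_aB_{c\bar b}}
=\int\sum_b\Big|\sum_a\nabla_{\bar a}B_{a\bar b}\Big|^2
+\int\big(n\tr B^2-(\tr B)^2\big).$$
The left side is at most $\int|\nabla'B|^2$ by the Cauchy--Schwarz inequality.
Take $B=\chi'_j\Pi$. Since $\tr\Pi=\tr\Pi^2=k$ and $\tr(\Pi\nabla'\Pi)=0$, we
obtain
$$\int\chi_j'^2|\nabla'\Pi|^2+k\int|\partial\chi'_j|^2\ge k(n-k)\int\chi_j'^2.$$
Let $j\to\infty$. \qed

For a meromorphic function $h$, put
$$e(h)=\frac{|\partial h|^2}{(1+|h|^2)^2}=\Box\log(1+|h|^2).$$

\begin{proposition}\label{energy}
Let $\sigma_0,\sigma_1$ be linearly independent holomorphic sections of
$(\Omega^k)^{\otimes m}$ on $\bar X$, whose restrictions to $X^\circ$ lie in
$(\det\N)^{\otimes m}$. Then $h=\sigma_1/\sigma_0$ satisfies
$$\av(e(h))\le mk(k+1).$$
\end{proposition}
{\itshape Proof.} We may assume that $\sigma_0$ has no zero on $X^\circ$. For
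$t\ge0$ put
$$\psi_t=\log(|\sigma_0|^2+|\sigma_1|^2+t).$$
On $X^\circ$ we have $\psi_0=\log|\sigma_0|^2+\log(1+|h|^2)$, so (\ref{gauss})
gives
\begin{equation}\label{psi}
\Box\psi_0=e(h)+m|\nabla'\Pi|^2-mk(n+1).
\end{equation}
For $t>0$, the function $\psi_t$ is smooth on $X$, and it is integrable by (a).
It is the logarithm of the squared norm of the holomorphic section
$(\sigma_0,\sigma_1,\sqrt t)$ of a fixed Hermitian bundle of bounded curvature.
Hence $\Box\psi_t\ge-C$ with $C$ independent of $t$. By (b),
$$\int\chi_j\,\Box\psi_t=\int\psi_t\,\Box\chi_j\longrightarrow0 .$$
Apply Fatou's lemma to $\Box\psi_t+C$, first for $j\to\infty$ and then for
$t\to0$. It gives $\int_{X^\circ}\Box\psi_0\le0$. By (\ref{psi}) and Proposition
\ref{bochner},
$$\av(e(h))\le mk(n+1)-mk(n-k)=mk(k+1).$$
\qed

\section{Quotients of general type}
\begin{proposition}\label{eigen}
If there are $\N,\sigma_0,\sigma_1$ as in Proposition \ref{energy}, then
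$$\lambda_1(X)\le8mk(k+1).$$
\end{proposition}

Fact \ref{gap} and Proposition \ref{eigen} give our first theorem.
\begin{theorem}\label{gentype}
Let $X$ be the quotient of $\B^n$ by a congruence lattice, and let $k\ge1$.
\begin{itemize}
\item[\rm(i)] If there is a dominant rational map from $X$ to a smooth projective
variety $Y$ of dimension $k$ with $h^0(Y,mK_Y)\ge2$, then $n\le8mk(k+1)$.
\item[\rm(ii)] There is a number $n_0(k)$, depending only on $k$, such that for
$n>n_0(k)$ the variety $X$ dominates no $k$-dimensional variety of general type.
\item[\rm(iii)] If $n>8k(k-1)$, then any $k$ linearly independent holomorphic
$1$-forms on $\bar X$ have a non-zero wedge product.
\end{itemize}
\end{theorem}

For the proofs we need two facts. The first is Hersch's lemma \cite{Her}, and the
second is due to Hacon--McKernan \cite{HM}, Takayama \cite{Tak} and Tsuji.
\begin{fact}\label{hersch}
A finite measure without atoms on $\Ps^1=S^2\subset\R^3$ can be moved by a
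M\"obius transformation to a measure whose centre of mass is the origin.
\end{fact}
\begin{fact}\label{pluri}
There is an integer $m(k)$ such that $|m(k)K_Y|$ defines a birational map for
every smooth projective $k$-dimensional variety $Y$ of general type.
\end{fact}

{\itshape Proof of Proposition \ref{eigen}.} The function $h=\sigma_1/\sigma_0$
is not constant, so the image of the volume of $X$ under $h$ has no atoms. By
Fact \ref{hersch}, after replacing $\sigma_0,\sigma_1$ by another basis of their
span, the three coordinates $f_1,f_2,f_3$ of $h:X^\circ\to S^2$ have mean zero.
We have
$$\sum_if_i^2=1,\qquad\sum_i|df_i|^2=8e(h).$$
The $f_i$ are bounded, and they have finite energy by Proposition \ref{energy}.
By (c) they belong to the Sobolev space $H^1(X)$. Summing the inequalities
$\lambda_1\av(f_i^2)\le\av(|df_i|^2)$, we get
$\lambda_1\le8\av(e(h))\le8mk(k+1)$. \qed

{\itshape Proof of Theorem \ref{gentype}.} (i) Let $X^\circ$ be a Zariski open
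set on which the map is a submersion, and let $\N$ be the pull-back of
$\Omega^1_Y$. Two independent sections of $mK_Y$ pull back to independent
sections of $(\Omega^k)^{\otimes m}$. These are holomorphic on $\bar X$, since the
map is defined outside a subset of codimension $2$. Thus
$n-\frac14\le8mk(k+1)$, and $n$ is an integer.

(ii) By Fact \ref{pluri} we can take $n_0(k)=8m(k)k(k+1)$.

(iii) Suppose that the wedge product of $\eta_1,\dots,\eta_k$ vanishes. After
renumbering, $\eta_1,\dots,\eta_j$ is a basis of their span $\N$ over the
function field, where $1\le j<k$. Write $\eta_k=\sum_{i\le j}h_i\eta_i$. Some
$h_i$ is not constant. Put $\sigma_0=\eta_1\wedge\dots\wedge\eta_j$, and let
$\sigma_1=h_i\sigma_0$ be the form obtained by replacing $\eta_i$ with $\eta_k$.
Proposition \ref{eigen} with $m=1$ gives $n\le8j(j+1)\le8k(k-1)$. \qed

For example, $n_0(1)=16$ and $n_0(2)=96$ are admissible, since
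$h^0(2K_Y)\ge2$ for every surface of general type.

\section{Theta series on the ball}
From now on we fix $k$ with $2\le k\le n/2$. Let $\A$ and $\A_f$ be the adeles
and the finite adeles of $F$, and put $E_f=E\otimes_F\A_f$. Fix a non-trivial
character $\psi$ of $\A/F$ and a non-zero $\delta\in E$ with
$\bar\delta=-\delta$.

Let $W$ be a totally positive definite Hermitian space over $E$. Then
$V\otimes_EW$ is a symplectic space over $F$ with the form
$\tr_{E/F}(\delta(\ ,\ )_V(\ ,\ )_W)$. Let
$$S(W)=S_\infty(W)\otimes S_f(W)$$
be the oscillator representation of its adelic Heisenberg group, where we take
the polynomial Fock space at infinity. We realize it by functions invariant under
the rational points, and denote by $\theta$ the evaluation at the identity. An
isometry $\g:W'\to W$ over $E$ induces a unitary map $\rho(\g):S(W')\to S(W)$
preserving $\theta$. We let $U(V)(\A)$ act on the smooth vectors by the Weil
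representation $\rho$, with the splitting character $\chi^{\dim W}$ for one fixed
$\chi$; see \cite{Kud}. The theta series of $\Psi\in S(W)$ is
$$\theta(\Psi)(g)=\theta(\rho(g)\Psi),\qquad g\in U(V)(\A).$$
We have $S(W\oplus W')=S(W)\otimes S(W')$ and
$\theta(\Psi\otimes\Psi')=\theta(\Psi)\theta(\Psi')$.

The following is the Siegel--Weil formula in the convergent range \cite{Wei} for
the doubled space $W\oplus(-W)$, written as in \cite{Li}. There is only one orbit
in the Eisenstein series, because $W$ is anisotropic.
\begin{fact}\label{SW}
If $2\dim W<n+1$, then the theta series are square integrable, and for
$\Psi,\Psi'\in S(W)$ we have
$$\int_{U(V)(F)\backslash U(V)(\A)}\theta(\Psi)\overline{\theta(\Psi')}
=\sum_{\g\in U(W)(F)}\langle\rho(\g)\Psi,\Psi'\rangle .$$
The series converges absolutely.
\end{fact}

Since $n+1\ge2k+1$, the space $V$ contains $k$ orthogonal hyperbolic planes at
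every finite place. Fix such planes, compatible with a lattice of $V$ at almost
all places. In the corresponding mixed model \cite{Kud}, an element $\f$ of
$S_f(W)$ is a locally constant function of compact support on
$W_f^k=(W\otimes\A_f)^k$. Its values lie in the oscillator representation
$S_0(W)$ attached to the orthogonal complement of the planes. We use two
properties of this model.
\begin{itemize}
\item[(d)] An isometry $\g$ sends $\f$ to $x\mapsto\rho_0(\g)\f(\g^{-1}x)$, where
$\rho_0(\g)$ is unitary. The same holds for local isometries.
\item[(e)] The group $U(V)(\A_f)$ contains the additive group of Hermitian
$(k\times k)$ matrices $b$, and $b$ acts as multiplication by
$\psi(\tr b\,(x,x))$. Here $(x,x)$ is the Gram matrix of $x$.
\end{itemize}

We call $x\in W_f^k$ {\em regular} if its $k$ entries generate the completion of
an $O_E$-lattice $\Lambda$ of full rank in $W$. For regular $x$ and
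$\Psi\in S(W')$ with $\dim W'=\dim W$, we define the coefficient
$$\Psi^\natural(x)=\sum_{\g:W'\to W}(\rho(\g)\Psi)(x)\ \in\
S_\infty(W)\otimes S_0(W),$$
where $\g$ runs over the isometries over $E$. The sum is finite. Indeed, for a
non-zero term $\g^{-1}$ maps $\Lambda$ into a fixed lattice, and the spaces are
totally definite.

\begin{proposition}\label{line}
Let $\dim W=1$ and $\Psi\in S(W)$. If $\Psi^\natural(x)=0$ for every regular
$x\in W_f^k$, then $\theta(\Psi)=0$.
\end{proposition}
{\itshape Proof.} The sum $\sum_{\mathfrak p}N(\mathfrak p)^{-k}$ over the primes
of $E$ converges, so almost every $x$ is regular. For $t\in U(W)(F)$ with
denominator ideal $\mathfrak d$, we have
$$\int\|\Psi(t^{-1}x)\|\,\|\Psi(x)\|\,dx=O(N(\mathfrak d)^{-k}).$$
The ideal $\mathfrak d$ determines $t$ up to a root of unity, so these integrals
have a finite sum. Fact \ref{SW} now gives
$\|\theta(\Psi)\|^2=\int\langle\Psi^\natural(x),\Psi(x)\rangle dx=0$. \qed

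\begin{proposition}\label{coeff}
Let $W_\alpha$ be finitely many spaces of dimension $k$, and let
$\Psi_\alpha\in S(W_\alpha)$. If $f=\sum_\alpha\theta(\Psi_\alpha)$ vanishes on
$G_\infty$, then $\sum_\alpha\Psi_\alpha^\natural(x)=0$ for every $W$ of
dimension $k$ and every regular $x\in W_f^k$.
\end{proposition}
{\itshape Proof.} We first show that $f$ is orthogonal to $\theta(\Psi')$ for
every $\Psi'\in S(W)$. By strong approximation, $f$ vanishes on $G(\A)$. The
integral of $f\overline{\theta(\Psi')}$ along the fibres of the determinant is a
continuous function $I$ on $U(1)(F)\backslash U(1)(\A)$, and $I(1)=0$. It is
enough to prove that $I$ is constant.

Suppose that its Fourier coefficient at a character $\nu$ is not zero. Let $v$ be
a finite place split in $E$. There $U(V)$ is $GL_{n+1}(F_v)$. It acts linearly on
the Schwartz functions of $(n+1)\times k$ matrices, up to a character depending
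only on $k$. So the Fourier coefficient gives a non-zero distribution on the
$(n+1)\times2k$ matrices, which transforms under $\nu_v(\det)^{\pm1}$ times a
power of $|\det|$. By the localization principle (\cite{BZ}, \S6, and \cite{Ber}),
some orbit carries such a distribution. Hence $\nu_v(\det)$ is positive on the
stabilizer of a point of this orbit. The determinant is surjective on that
stabilizer, because $2k<n+1$. Thus the unitary character $\nu_v$ is trivial. The
primes of $E$ split over $F$ have density one, so $\nu=1$, and $I$ is constant.

We now choose $\Psi'$. Let $\Lambda$ be the lattice generated by $x$. Identify
with $W$ those $W_\alpha$ which are isometric to it. Let $T_0$ be a finite set of
finite places, containing for every other $W_\alpha$ a place at which it differs
from $W$. We take $T_0$ so large that all data are unramified outside it. In
particular, for $W_\alpha=W$ and $v\notin T_0$, the $v$-component of
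$\Psi_\alpha$ is $1_{\Lambda_v^k}\otimes s_v$, where $s_v$ is a unit vector fixed
by $U(\Lambda_v)$. For a finite set $T\supset T_0$ we take $\Psi'$ as follows,
normalizing the characteristic functions at $v\in T$ to have integral $1$.
\begin{itemize}
\item At infinity it is arbitrary.
\item At $v\in T_0$ it is the characteristic function of a small neighbourhood of
$x_v$, times an arbitrary vector of the local $S_0(W)$. The neighbourhood consists
of bases of $\Lambda_v$, and every translate of $\Psi_\alpha$ under $U(W_v)$ is
constant on it. This is possible, since the elements of $U(W_v)$ which move a
basis of $\Lambda_v$ into a given compact set form a compact set.
\item At $v\in T\setminus T_0$ it is the characteristic function of the set of
all bases of $\Lambda_v$, times $s_v$.
\item At $v\notin T$ it is $1_{\Lambda_v^k}\otimes s_v$.
\end{itemize}

Suppose that $W_\alpha$ differs from $W$ at $v\in T_0$. Then the Gram matrices on
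the supports of $\Psi_\alpha$ and $\Psi'$ at $v$ form disjoint compact sets,
because a non-degenerate Gram matrix determines the space. By (e) and Fourier
inversion, some compactly supported average of unipotent elements fixes $\Psi'$
and kills $\Psi_\alpha$. Hence $\theta(\Psi_\alpha)$ is orthogonal to
$\theta(\Psi')$. Note that $\Psi_\alpha^\natural(x)=0$ for these $\alpha$.

For the remaining $\alpha$, Fact \ref{SW} gives
$$\sum_\alpha\sum_{\g\in U(W)(F)}\langle\rho(\g)\Psi_\alpha,\Psi'\rangle=0 .$$
At $v\in T\setminus T_0$, the local factor of a term is $1$ if
$\g\Lambda_v=\Lambda_v$, and $0$ otherwise. So the series for $T$ is the subseries
of the absolutely convergent series for $T_0$, taken over the $\g$ which preserve
$\Lambda_v$ for all $v\in T\setminus T_0$. Letting $T$ exhaust the finite places,
we retain the $\g$ which preserve $\Lambda_v$ for all $v\notin T_0$. The resulting
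sum is the inner product of $\sum_\alpha\Psi_\alpha^\natural(x)$ with an arbitrary
pure tensor whose components outside $T_0$ are the $s_v$. The vector
$\sum_\alpha\Psi_\alpha^\natural(x)$ has these components too, so it is zero.
\qed

Let $\E$ be a set of representatives of the totally positive elements of $F$
modulo norms from $E$. For $\e\in\E$, let $W_\e$ be the line $E$ with the form
$\e a\bar a$. Scaling by $\sqrt\e$ identifies all the $S_\infty(W_\e)$ with one
space $S_\infty$, on which $U(1)(F\otimes\R)$ acts. For $p\in S_\infty$ and
$\f=(\f_\e)\in\bigoplus_\e S_f(W_\e)$, put
$$\theta(p,\f)=\sum_\e\theta(p\otimes\f_\e)\big|_{G_\infty}.$$
This is a real analytic function on the connected group $G_\infty$.

We choose the sign of $\delta$ at the first place so that the symplectic space
$V\otimes W_\e$, with a rational symplectic basis, gives a holomorphic embedding
$\jmath$ of $\B^n$ in the Siegel upper half space of degree $d(n+1)$. For
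$E=\Q(\sqrt{-3})$ and $n=3$, the embedding of \cite{Mat} is of this kind. By a
{\em theta constant on $\B^n$} we mean a finite linear combination of the
functions $\vartheta_{a,b}\circ\jmath$ with rational characteristics $a,b$, for
one fixed $\jmath$.

In the Fock model at the first place, let $z_1,\dots,z_n$ and $w$ be the
variables belonging to the positive and negative parts of $V$. The vector $1$ is
the Gaussian, and suitable elements $D_a$ of the complexified Lie algebra of
$G_\infty$ send it to $z_aw$. The next fact is the classical translation between
the two kinds of theta series.
\begin{fact}\label{classical}
There is a nowhere vanishing function $j$ on $G_\infty$ such that, for every
theta constant $\vartheta$ on $\B^n$, the function $j(g)\vartheta(g\cdot0)$ is of
the form $\theta(1,\f)$.
\end{fact}
The following is proved in \cite{GR} for $n=2$ and in \cite{Liu} in general
(Proposition 4.13 and its proof; see also Theorem 4.18). It extends the result of
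\cite{BMM} for compact quotients.
\begin{fact}\label{oneform}
Let $F=\Q$. For every holomorphic $1$-form on $\bar X$ there is a $\f$ such that
its components in the left invariant coframe on $G_\infty$ are
$\theta(z_1,\f),\dots,\theta(z_n,\f)$.
\end{fact}

\section{The independence of theta constants}
\begin{proposition}\label{det}
Let $P$ be an eigenspace of $U(1)(F\otimes\R)$ in $S_\infty$, and let
$p_1,\dots,p_k\in P$ be linearly independent. Suppose that no non-trivial linear
combination $\f$ of $\f_1,\dots,\f_k$ satisfies $\theta(p,\f)=0$ for all $p\in P$.
Then
$$\det\big(\theta(p_a,\f_i)\big)_{1\le a,i\le k}$$
is not identically zero.
\end{proposition}

This proposition gives our second theorem.
\begin{theorem}\label{indep}
Let $2k\le n$.
\begin{itemize}
\item[\rm(i)] Any $k$ linearly independent theta constants on $\B^n$ satisfy no
non-trivial homogeneous polynomial relation.
\item[\rm(ii)] If $X$ is not compact, any $k$ linearly independent holomorphic
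$1$-forms on $\bar X$ have a non-zero wedge product.
\end{itemize}
\end{theorem}
{\itshape Proof.} The case $k=1$ is trivial.

(i) Let $f_i=\theta(1,\f_i)$ be given by Fact \ref{classical}. Suppose that
$R(f_1,\dots,f_k)=0$, with $R\ne0$ homogeneous of the smallest degree. Apply
Euler's identity and the derivations $D_1,\dots,D_{k-1}$. We get
$$\sum_i\theta(p,\f_i)\,(\partial_iR)(f_1,\dots,f_k)=0
\qquad\text{for }p=1,\ z_1w,\ \dots,\ z_{k-1}w .$$
These $k$ vectors lie in one eigenspace, since $U(1)$ commutes with $G_\infty$. By
Proposition \ref{det} and analyticity, all the $(\partial_iR)(f_1,\dots,f_k)$
vanish. This contradicts the choice of $R$.

(ii) By Fact \ref{oneform}, one component of the wedge product is the determinant
of Proposition \ref{det} for $p_a=z_a$. \qed

In order to prove Proposition \ref{det}, we introduce some notation. A
{\em point} is a pair $x=(\e,y)$, where $\e\in\E$ and the row vector $y\in E_f^k$
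is regular for $W_\e$. For $p\in P$ we can write
$$(p\otimes\f_{i,\e})^\natural(y)=p\otimes c_i(x),\qquad c_i(x)\in S_0(W_\e),$$
with $c_i$ independent of $p$. By Proposition \ref{line} and our assumption, the
functions $c_1,\dots,c_k$ on the set of points are linearly independent. Put
$$L(x)=\{(\ell(c_1(x)),\dots,\ell(c_k(x)))\mid
\ell\in{\rm Hom}(S_0(W_\e),\C)\}\subset\C^k .$$
The subspaces $L(x)$ span $\C^k$.

A {\em frame} is a list ${\bf x}=(x_1,\dots,x_k)$ of points $x_j=(\e_j,y_j)$ such
that the matrix $y$ with rows $y_j$ belongs to $GL_k(E_f)$. Equivalently, it is a
regular element for $W_{\boldsymbol\e}=W_{\e_1}\oplus\dots\oplus W_{\e_k}$. We put
$$C({\bf x})=\sum_{\sigma\in S_k}\sgn(\sigma)\,
c_{\sigma(1)}(x_1)\otimes\dots\otimes c_{\sigma(k)}(x_k),\qquad
\vol({\bf x})=\frac{|\det y|_f}{N_{F/\Q}(\e_1\cdots\e_k)}.$$
Here $|\cdot|_f$ is the module of $E_f^\times$, so that $|a|_f=N_{E/\Q}(a)^{-1}$
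for $a\in E^\times$. Applying products of linear forms, we see that
$C({\bf x})\ne0$ if and only if there is a basis $\xi_1,\dots,\xi_k$ of $\C^k$
with $\xi_j\in L(x_j)$. We call an isometry
$W_{\boldsymbol\e'}\to W_{\boldsymbol\e}$ {\em monomial} if it maps coordinate
lines to coordinate lines.

\begin{proposition}\label{exist}
There are frames with $C({\bf x})\ne0$, and $\vol$ attains its maximum on them.
\end{proposition}
{\itshape Proof.} Choose points $x_j$ and a basis $\xi_j\in L(x_j)$. Let $T$ be a
finite set of finite places outside which the $\f_i$ are unramified and each
$y_j$ is primitive at every prime of $E$. Only elements $t\in U(1)(F)$ which are
units outside $T$ contribute to $c_i(x_j)$. So $c_i(x_j)$ does not change when we
replace $y_j$ outside $T$ by the $j$-th unit vector. Nor does it change under a
small perturbation of $y_j$ at $T$, since only finitely many $t$ are involved.
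Such a perturbation makes $y$ invertible.

Let $N$ be an integer such that the $\f_{i,\e}$ are supported in
$N^{-1}\hat O_E^k$. If $C({\bf x})\ne0$, then the $\e_j$ lie in a fixed finite
set, and $y_j\in t_jN^{-1}\hat O_E^k$ for some $t_j\in U(1)(F)$. As $|t_j|_f=1$,
the number $|\det y|_f$ is $N^{2dk}$ divided by a positive integer. Hence the
maximum is attained. \qed

\begin{proposition}\label{exchange}
Let ${\bf x}$ have the largest volume among the frames with $C\ne0$. If
$\g:W_{\boldsymbol\e'}\to W_{\boldsymbol\e}$ is an isometry with
$C(\g^{-1}{\bf x})\ne0$, then $\g$ is monomial.
\end{proposition}
{\itshape Proof.} Put ${\bf x}'=\g^{-1}{\bf x}$, and choose bases
$\xi_j\in L(x_j)$ and $\xi'_i\in L(x'_i)$. Write
$$y'_i=\sum_ja_{ij}y_j\quad(a_{ij}\in E),\qquad \xi'_i=\sum_jM_{ij}\xi_j .$$
At each infinite place $v$, the matrix $u_v$ with entries
$a_{ij}(\e'_i/\e_j)^{1/2}$ is unitary. We use descending induction on the number
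of pairs $(x_j,\xi_j)$ common to the two lists. If all are common, then $\g$ is
monomial. Otherwise, after reordering, the pairs with index $>r$ agree, where
$r\ge1$. The last $k-r$ rows of $(a_{ij})$ and $M$ are then those of the identity
matrix, so their upper left $(r\times r)$ blocks are invertible.

Consider the directed graph whose vertices are the $r$ rows and the $r$ columns
of these blocks. We draw an arrow from the column $j$ to the row $i$ if
$M_{ij}\ne0$, and from the row $i$ to the column $j$ if $a_{ij}\ne0$. An arrow
leaves every vertex, so there is a cycle. Take a shortest one, with the set of
rows $I$ and the set of columns $J$. There is no further arrow between its
vertices. Hence the submatrices $M_{IJ}$ and $a_{IJ}$ are invertible monomial
matrices.

Replace the pairs $(x_j,\xi_j)$, $j\in J$, by the pairs $(x'_i,\xi'_i)$,
$i\in I$. The new list ${\bf x}''$ is a frame because $\det a_{IJ}\ne0$, and
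$C({\bf x}'')\ne0$ because $\det M_{IJ}\ne0$. We have
$$\vol({\bf x}'')=\vol({\bf x})\,
\frac{N_{F/\Q}(\prod_{j\in J}\e_j)}
{N_{E/\Q}(\det a_{IJ})\,N_{F/\Q}(\prod_{i\in I}\e'_i)}
=\frac{\vol({\bf x})}{\prod_v|\det(u_v)_{IJ}|^2}.$$
The entries of a unitary matrix have absolute value at most $1$. By the
maximality of $\vol({\bf x})$, the non-zero entries of $(u_v)_{IJ}$ therefore have
absolute value $1$. So each of them is the only non-zero entry in its row and in
its column of $u_v$. Thus ${\bf x}''$ differs from ${\bf x}$ by a monomial isometry
and has the same volume. It has more pairs in common with ${\bf x}'$, and the
induction hypothesis applies to it. \qed

{\itshape Proof of Proposition \ref{det}.} Put
$$Q=\sum_{\pi\in S_k}\sgn(\pi)\,p_{\pi(1)}\otimes\dots\otimes p_{\pi(k)}\ne0 .$$
The determinant is the restriction to $G_\infty$ of the finite sum
$$\sum_{\boldsymbol\e'\in\E^k}\theta(\Psi_{\boldsymbol\e'}),\qquad
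\Psi_{\boldsymbol\e'}=Q\otimes\f_{1,\e'_1}\otimes\dots\otimes\f_{k,\e'_k}
\in S(W_{\boldsymbol\e'}).$$
Suppose that it vanishes, and let ${\bf x}$ be a frame as in Proposition
\ref{exchange}, which exists by Proposition \ref{exist}. By Proposition
\ref{coeff},
$$\sum_{\boldsymbol\e'}\ \sum_{\g:W_{\boldsymbol\e'}\to W_{\boldsymbol\e}}
(\rho(\g)\Psi_{\boldsymbol\e'})({\bf x})=0 .$$
We collect the terms into classes, putting $\g$ and $\g\mu$ together when $\mu$ is
monomial. The monomial isometries with a given target are parametrized by
$S_k\times U(1)(F)^k$. A permutation permutes the tensor factors and multiplies
$Q$ by its sign. The sum over $U(1)(F)^k$ replaces each $\f_i$ by $c_i$. Hence the
class of $\g$ contributes
$$\rho_\infty(\g)Q\otimes\rho_0(\g)\,C(\g^{-1}{\bf x}),$$
where $\rho_\infty(\g)$ is the infinite component of $\rho(\g)$. By Proposition
\ref{exchange}, this is zero except for the class of the identity. So
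$Q\otimes C({\bf x})=0$, which is a contradiction. \qed

\section{Appendix}
In this section, we give a topological meaning of Theorem \ref{indep}. It is
shown in \cite{Lub} that real hyperbolic arithmetic lattices of the simplest type
have congruence subgroups with free non-abelian quotients. For Picard modular
groups the opposite holds from dimension four on.

\begin{proposition}
A non-uniform congruence lattice $\Gamma$ of $PU(n,1)$, $n\ge4$, does not map onto
a free non-abelian group.
\end{proposition}
{\itshape Proof.} We may assume that $\Gamma$ is neat. A free quotient gives
linearly independent classes $\alpha_1,\alpha_2\in H^1(X,\R)$ with
$\alpha_1\cup\alpha_2=0$. A loop around a boundary divisor is central in a
Heisenberg lattice, so some power of it is a product of commutators. Hence
$H^1(X,\R)=H^1(\bar X,\R)$, and $\alpha_i=\eta_i+\bar\eta_i$ with $\eta_i$
holomorphic on $\bar X$.

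In $H^2(\bar X,\R)$, the class $\alpha_1\cup\alpha_2$ is a combination of boundary
divisors. So its $(2,0)$-part $\eta_1\wedge\eta_2$ is zero. By Theorem
\ref{indep} (ii) we have $\eta_2=t\eta_1$, where $t\notin\R$. Therefore
$\alpha_1\cup\alpha_2$ is the class of $(\bar t-t)\eta_1\wedge\bar\eta_1$. Let
$\kappa$ be the pull-back to $\bar X$ of a Fubini--Study form on the Baily--Borel
compactification. Then $\kappa^{n-1}$ has integral zero over every boundary
divisor, while $\int\eta_1\wedge\bar\eta_1\wedge\kappa^{n-1}\ne0$. This is a
contradiction. \qed

\end{document}
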